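\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Sobolev instability of the 3D two-fluid Euler--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{primary 35Q35, secondary 35L60, 35B35}
\keywords{Euler--Maxwell system, norm inflation, growth of Sobolev norms,
Cherenkov resonance}

\begin{document}

\begin{abstract}
Guo-Ionescu-Pausader (2016) showed that the constant equilibrium of the
two-fluid Euler--Maxwell system in $\R^3$ is globally stable under small,
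smooth, irrotational and spatially localized perturbations. We show that
stability fails without localization, however smooth the data are. There is an
exponent $s_0$ such that irrotational data which are arbitrarily small in any
given $H^M$ can reach size $\exp(t^{1/25})$ in $H^{s_0}$ at a late time $t$. The
equilibrium is also unstable in $H^s$ for every $s>\frac52$, and a generic
irrotational solution either breaks down or exceeds every polynomial bound. The
construction has parallels with the resonant data and the prescribed-potential approximation
that Holmer (2007) used for the Zakharov system.
\end{abstract}

\maketitle

\section{Introduction}

The two-fluid Euler--Maxwell system (EM) for a plasma in $\R^3$ is
$$
\text{EM}\quad\left\{
\begin{aligned}
&\partial_t n+\dv((1+n)v)=0\\
&\partial_t v+v\cdot\nabla v+c^2\nabla n+\eps^{-1}(E+v\times B)=0\\
&\partial_t \rho+\dv((1+\rho)u)=0\\
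&\partial_t u+u\cdot\nabla u+\nabla\rho-E-u\times B=0\\
&\partial_t E-b^2\curl B=(1+n)v-(1+\rho)u\\
&\partial_t B+\curl E=0 .
\end{aligned}\right.
$$
The electrons have density $1+n$ and velocity $v$, the ions have density
$1+\rho$ and velocity $u$, and $\eps>0$ is the mass ratio. The thermal speeds of
the ions and the electrons are $1$ and $c$, and the speed of light is $b$. We
assume throughout that $1<c<b$. We write $U=(n,v,\rho,u,E,B)$ and call $U$
\emph{admissible} if
\begin{equation}\label{E:adm}
\dv E=\rho-n,\qquad B=\eps\curl v=-\curl u .
\end{equation}
These conditions are Gauss's law and the absence of generalized vorticity. The
flow preserves them. Let $\mathcal X^s$ be the space of real admissible
$U\in H^s(\R^3)$, and let $\mathcal X^\infty=\bigcap_s\mathcal X^s$.

Global solutions near $U=0$ were constructed for one-fluid models by Guo
\cite{Guo98}, Germain-Masmoudi \cite{GM14} and Deng-Ionescu-Pausader
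\cite{DIP17}. For the full system the following is known.

\begin{theorem}[Guo-Ionescu-Pausader \cite{GIP16}]\label{T:GIP}
Suppose $\eps\le10^{-3}$, $1\le\eps c^2\le100$ and $b^2\ge6c^2$, and let
$N_0=10^4$. If $U_0$ is admissible and
$\delta=\|U_0\|_{H^{N_0}}+\|U_0\|_Z$ is sufficiently small, then the solution of
\textnormal{EM} is global, $\|U(t)\|_{H^{N_0}}\lesssim\delta$ for all $t\ge0$,
and $\|U(t)\|_{W^{4,\infty}}$ decays at an integrable rate.
\end{theorem}

The norm $Z$ imposes spatial localization, roughly a little more than one power
of $|x|$ in $L^2$. The conserved energy and the local theory need no such
hypothesis. It is therefore natural to ask whether the equilibrium is stable in
unweighted Sobolev spaces, perhaps with a loss of derivatives. For several
classes of cubic dispersive equations, Ifrim-Tataru \cite{IT23} have shown that
localization can be removed. To our knowledge the question has been open for EM.
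We answer it negatively.

The first theorem says that no amount of regularity can replace localization.
Neither can a weight $\la x\ra^\mu$ with $\mu<\frac12$.

\begin{theorem}\label{T:loss}
There is $s_0=s_0(\eps,c,b)$ with the following property. Let $M\ge3$,
$0<\kappa\le\frac1{25}$ and $0\le\mu<\frac12-\kappa$. For every sufficiently
large $L$ there are admissible Schwartz data $U_0$ with
$$\|\la x\ra^\mu U_0\|_{H^M}\lesssim L^{\kappa+\mu-\frac12}$$
such that the solution of \textnormal{EM} exists on $[0,L]$ and satisfies
$$\sup_{0\le t\le L}\|U(t)\|_{H^3}\lesssim L^{\kappa-\frac12},\qquad
\|U(L)\|_{H^{s_0}}\ge\exp(L^\kappa).$$
\end{theorem}

The mechanism is a Cherenkov resonance. Ion waves are slower than electron
sound. Hence there is a surface of wave vectors whose ion waves look stationary
to an observer who moves along the $x_3$-axis with speed $c$. By filling a
$1/L$-neighborhood of this surface we obtain a wave of $L^2$ norm $a\sqrt L$
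which has size $a$ at the observer for a time $L$. Thus $aL=L^\kappa$ can be
large while the data are small. We shape the wave so that the local speed of
electron sound decreases along the axis and increases away from it. A packet of
electron sound is then confined near the axis, and its frequency is multiplied
by about $e^{aL}$.

If the data and the solution are measured in the same norm, the instability
covers the whole range of the classical local theory.

\begin{theorem}\label{T:same}
Let $\frac52<\sigma<s$. Then the conclusion of Theorem \ref{T:loss} holds with
$H^M$ and $H^{s_0}$ both replaced by $H^s$, and with $H^3$ replaced by
$H^\sigma$.
\end{theorem}

Both theorems are proved in \S\ref{S:inflation}. The last theorem, proved in
\S\ref{S:generic}, shows that the growth occurs along single orbits and is
typical. Here $T^*\in(0,\infty]$ denotes the lifespan of the solution.

\begin{theorem}\label{T:generic}
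Let $0<\kappa<\frac1{25}$. Suppose that either $s>\frac52$ and
$\mathcal X=\mathcal X^s$, or $s=s_0$ and $\mathcal X=\mathcal X^\infty$. Let
$\mathcal O\subset\mathcal X$ be the open set where $1+n>0$ and $1+\rho>0$. Then
the data whose solutions satisfy
$$\sup_{0\le t<T^*}e^{-t^\kappa}\|U(t)\|_{H^s}=\infty$$
form a dense $G_\delta$ subset of $\mathcal O$.
\end{theorem}

In particular there are such data in every neighborhood of $0$. We do not decide
whether $T^*$ is finite for them. We also do not compute $s_0$, and the exponent
$\frac1{25}$ is not optimized.

Our construction has parallels in the work of Holmer \cite{Hol07} on the Zakharov system,
which is an envelope approximation to EM \cite{Tex07}. He obtains norm inflation
by placing the data on thin frequency intervals where the Schr\"odinger and
acoustic phases cancel, and then comparing the solution with the linear flow.
Following Christ-Colliander-Tao \cite{CCT03}, he also lets a free sound wave act
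as a prescribed potential in a moving frame. Our data are also resonant, and our ion wave plays a similar role. The
quantity that the resonance drives linearly in time is now the logarithm of a
frequency.

Several ideas are borrowed. Short-wave perturbations of a flow with large
deformation go back to Friedlander-Vishik \cite{FV91}. Bourgain-Li \cite{BL15}
combined them with the gluing of distant pieces. The use of many iterates to
beat an energy estimate is due to Grenier \cite{Gre00}, the wave packet expansion
is modeled on Combescure-Robert \cite{CR97}, and the Baire argument follows Hani
\cite{Han14}. In physics, conical waves drive the inverse Cherenkov accelerator
\cite{FP83}, and a moving gradient of wave speed produces the blue shift at an
optical horizon \cite{Phi08}.

The closest earlier results that we know are the following. Lu-Texier
\cite{LT15} prove resonant instabilities of highly oscillatory solutions of
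semilinear hyperbolic systems. Langella-Maspero-Murgante-Terracina \cite{LMMT26}
obtain Sobolev growth from a quasilinear transport term for periodic water waves
with constant vorticity. Chen \cite{Che26} constructs unbounded orbits for the
cubic Schr\"odinger equation on $\mathbb T^2$. None of these concerns the
equilibrium of EM in $\R^3$.

\medskip\noindent\textbf{Notation}. We write $x=(x_\perp,x_3)$, $k=|\xi|$ and
$\|\cdot\|_q=\|\cdot\|_{L^q(\R^3)}$. Implicit constants may depend on
$\eps,c,b$ and on fixed indices. They never depend on $L$, or on the parameters
$N,\delta$ introduced below.

\section{The local theory}\label{S:local}

The system has the form
$$\partial_tU+\sum_jA_j(U)\partial_jU=\mathcal BU+q(U),$$
where $A_j$ is affine in $U$, $\mathcal B$ is constant, and $q$ is quadratic.
Let
$$S(U)=\diag(\eps c^2,\ \eps(1+n),\ 1,\ 1+\rho,\ 1,\ b^2).$$
Then $S(U)A_j(U)$ is symmetric and $S(0)\mathcal B$ is skew-symmetric.

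We use the following standard facts \cite{Kat75,Maj84}. For $s>\frac52$, data in
$H^s$ with positive densities have a unique maximal solution in
$C([0,T^*);H^s)$. It depends continuously on the data on compact subintervals,
and higher regularity persists. If $T^*<\infty$, then the $H^s$ norm is
unbounded. (A bound in $H^s$ keeps the densities away from zero, by the
continuity equations.) Compact supports spread with speed at most $b$.

\begin{lemma}[Differences]\label{L:diff}
Let $\sigma>\frac52$. There are $m$ and $C$ such that the following holds for
large $L$ and $T\le L$. Let $Z$ be smooth, with $\|Z\|_\infty\le\frac14$, and
solve \textnormal{EM} on $[0,T]$ up to an error $F$. Let $U$ be a solution, put
$W=U-Z$, and suppose $\|W(t)\|_{H^\sigma}\le L^{-1}$ on $[0,T]$. Then for
$\sigma'\in\{0,\sigma\}$,
$$\|W\|_{L^\infty_tH^{\sigma'}}\le
C\exp\big(C\|Z\|_{L^1_tW^{m,\infty}}\big)
\big(\|W(0)\|_{H^{\sigma'}}+\|F\|_{L^1_tH^{\sigma'}}\big).$$
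\end{lemma}

\begin{proof}
Differentiate $\int S(U)\la D\ra^{\sigma'}W\cdot\la D\ra^{\sigma'}W$. The terms
with constant coefficients cancel, by the symmetry and skew-symmetry above. By
the commutator estimate of \cite{KP88}, the other terms are bounded by
$$C(\|Z\|_{W^{m,\infty}}+\|W\|_{H^\sigma})\|W\|_{H^{\sigma'}}^2
+C\|F\|_{H^{\sigma'}}\|W\|_{H^{\sigma'}}.$$
Now apply Gronwall's inequality.
\end{proof}

For admissible $U$, the magnetic forces cancel the rotational parts of
$v\cdot\nabla v$ and $u\cdot\nabla u$. So EM becomes
$\partial_tU=\mathcal LU+Q(U,U)$, where $\mathcal L$ is the linear part and $Q$
is the symmetric bilinear map with
\begin{equation}\label{E:Q}
Q(U,U)=\big(-\dv(nv),\ -\tfrac12\nabla|v|^2,\ -\dv(\rho u),\
-\tfrac12\nabla|u|^2,\ nv-\rho u,\ 0\big).
\end{equation}
The values of $Q$ are admissible, and $\mathcal L$ preserves \eqref{E:adm}.

An admissible solution of $\partial_tU=\mathcal LU$ is determined by $n$,
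$\rho$, the divergence-free part of $E$, and their time derivatives. On the
Fourier side, the divergence-free part of $E$ oscillates with frequency
$\omega_b=(1+\eps^{-1}+b^2k^2)^{1/2}$. The pair $y=(\sqrt\eps\,\hat n,\hat\rho)$
solves $\ddot y+D(k)y=0$, where
$$D(k)=k^2\begin{pmatrix}c^2&0\\0&1\end{pmatrix}+D_0,\qquad
D_0=\begin{pmatrix}\eps^{-1}&-\eps^{-1/2}\\-\eps^{-1/2}&1\end{pmatrix}\ge0 .$$
Let $\omega_i^2<\omega_e^2$ be the eigenvalues of $D(k)$. The kernel of $D_0$ is
spanned by $(\sqrt\eps,1)$. The Rayleigh principle therefore gives, for $k>0$,
\begin{equation}\label{E:slow}
k^2<\omega_i^2\le\frac{\eps c^2+1}{\eps+1}k^2<c^2k^2,\qquad
\lim_{k\to\infty}\omega_i(k)/k=1 .
\end{equation}
Since $\mathcal L$ is skew-adjoint for the inner product defined by $S(0)$, on
admissible functions we have
\begin{equation}\label{E:diag}
e^{t\mathcal L}=\sum_{\omega\in\{\omega_i,\omega_e,\omega_b\}}\ \sum_\pm
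e^{\pm it\omega(|D|)}\Pi_{\omega,\pm},
\end{equation}
where the $\Pi_{\omega,\pm}$ are bounded Fourier multipliers on $L^2$.

\begin{lemma}[Strichartz estimates]\label{L:Str}
Suppose $\frac1p+\frac1q=\frac1{\tilde p}+\frac1{\tilde q}=\frac12$ and
$2<p,\tilde p\le\infty$. If $F$ is admissible and has spatial Fourier support in
$|\xi|\le R$, where $R\ge1$, then
$$\Big\|\int_0^te^{(t-t')\mathcal L}F(t')\,dt'\Big\|_{L^p_tL^q_x}
\lesssim R^{\frac4p+\frac4{\tilde p}}\|F\|_{L_t^{\tilde p'}L_x^{\tilde q'}}.$$
\end{lemma}

\begin{proof}
Let $\omega$ be one of the three frequencies and put
$\nu=d(\omega^2)/d(k^2)$. For $\omega_b$ we have $\nu=b^2$. For $\omega_i$ and
$\omega_e$ we have $1\le\nu\le c^2$ and $|\nu'(k)|\lesssim k$, because the
eigenvalues of $D(k)$ differ by at least $2\eps^{-1/2}$. In all cases
$k\lesssim\omega\lesssim\la k\ra$ and $\omega'=k\nu/\omega$. The kernel of
$e^{it\omega(|D|)}1_{|D|\le R}$ is a constant multiple of
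$$\int_0^Re^{it\omega}\,\frac{k\sin k|x|}{|x|}\,dk
=\int_0^R\omega'e^{it\omega}\,\frac{\omega}{\nu}\frac{\sin k|x|}{|x|}\,dk .$$
One integration by parts shows that this is $O(R^4|t|^{-1})$. Interpolation, the
$TT^*$ argument and \eqref{E:diag} give the homogeneous estimate with constant
$R^{4/p}$, and its dual. The retarded estimate follows from the Christ-Kiselev
lemma \cite{CK01}.
\end{proof}

\section{A resonant ion wave}\label{S:linear}

Electron sound travels in the direction $e_3$ with speed
$v_3+c\sqrt{1+n}$. The linear part of this speed is
$$\ell(U)=v_3+\tfrac c2n .$$
We now build a linear wave for which $\ell$ is nearly stationary in the frame
$x_3=ct$. We call a function \emph{axisymmetric} if it is invariant under the
natural action of the rotations about the $x_3$-axis.

\begin{lemma}\label{L:V}
There are smooth functions $\chi,g$ with bounded derivatives of all orders, with
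$1\le\chi\le2$ on $[-2,2]$, $g(0)=0$ and $g'(0)=-1$, such that the following
holds. For large $L$ there is a real, admissible, axisymmetric solution $V$ of
$\partial_tV=\mathcal LV$, Schwartz in $x$ and with Fourier support in a fixed
ball, such that
\begin{gather}
\|\la x\ra^\mu V(0)\|_{H^m}\lesssim L^{\mu+\frac12}\qquad(0\le\mu\le1,\ m\ge0),
\label{E:V1}\\
|\partial_x^\alpha V(t,x)|\lesssim\la x-cte_3\ra^{-1},\qquad
\Big|\frac d{dt}\big[\partial_x^\alpha V(t,cte_3)\big]\Big|\lesssim L^{-1},
\label{E:V2}\\
\ell(V)(t,ze_3)=\chi\Big(\frac z{cL}\Big)g(z-ct),\qquad
\partial_1^2\ell(V)(t,cte_3)=\chi\Big(\frac tL\Big)+O(L^{-1}).\label{E:V3}
\end{gather}
\end{lemma}

\begin{proof}
Write $\omega=\omega_i$.

\textbf{Step 1}. Let $(\sqrt\eps\,n,\rho)$ be an eigenvector of $D(k)$ for
$\omega^2$. Then $n\ne0$, because $D(k)$ is not diagonal. The vector
$$\mathbf e(\xi)=\Big(n,\ \frac{\omega n}{k^2}\xi,\ \rho,\
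\frac{\omega\rho}{k^2}\xi,\ -i\frac{\rho-n}{k^2}\xi,\ 0\Big)$$
gives an admissible plane wave $e^{i(x\cdot\xi-t\omega)}\mathbf e(\xi)$. For
$\xi_3>0$ we have $\ell(\mathbf e)=(\omega\xi_3k^{-2}+\frac c2)n\ne0$. We
normalize $\mathbf e$ so that $\ell(\mathbf e)=1$.

\textbf{Step 2}. By \eqref{E:slow}, the resonant set $\{c\xi_3=\omega(|\xi|)\}$
is a surface of revolution with the analytic profile
$$k\mapsto(R(k),\omega(k)/c),\qquad R(k)=(k^2-\omega^2/c^2)^{1/2}>0 .$$
The profile starts at the origin and $\omega/k$ is not constant, so it is not a
straight line. Also $\omega'>0$. Hence the Gaussian curvature of the surface is
nonzero for $k$ in some compact interval $I\subset(0,\infty)$, and $R$ is not
constant on $I$. Choose a complex-valued $\beta\in C_c^\infty(I)$ with
$$\Re\int\beta\,dk=0,\qquad \Re\int i\beta\,\frac\omega c\,dk=-1,\qquad
\Re\int\beta R^2\,dk=-2,$$
and put $g(y)=\Re\int\beta e^{i\omega y/c}dk$. Choose an even
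$\eta\in C_c^\infty(\R)$, $\eta\ge0$, such that
$\chi(\tau)=\int\eta(\varsigma)e^{i\varsigma\tau}d\varsigma$ lies between $1$
and $2$ on $[-2,2]$.

\textbf{Step 3}. Define
$$V(t,x)=\Re\int_{\R^3}e^{i(x\cdot\xi-t\omega)}\,\frac{cL}{2\pi k}\,
\eta\big(L(c\xi_3-\omega)\big)\,\beta(k)\,\mathbf e(\xi)\,d\xi .$$
The amplitude is $O(L)$, it is supported on a set of measure $O(L^{-1})$, and a
derivative in $\xi$ costs a factor $L$. This gives \eqref{E:V1}.

Now use the coordinates $k$, $\varsigma=L(c\xi_3-\omega)$ and the polar angle
$\varphi$ of $\xi_\perp$. Since $d\xi=k\,dk\,d\xi_3\,d\varphi$,
\begin{equation}\label{E:V4}
V(t,x)=\Re\int\eta(\varsigma)e^{it\varsigma/L}
\Big[\iint e^{i(x-cte_3)\cdot\xi}\beta(k)\mathbf e(\xi)\,
\frac{d\varphi}{2\pi}\,dk\Big]d\varsigma .
\end{equation}
The bracket is the Fourier transform of a smooth density on a surface whose
Gaussian curvature is bounded away from zero. Stationary phase
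\cite[Ch.~VIII]{Ste93} gives the first bound in \eqref{E:V2}. The second is
immediate from \eqref{E:V4}.

On the axis, the total phase equals $\omega(z-ct)/c+\varsigma z/(cL)$. This
gives the first identity in \eqref{E:V3}. The second follows because the average
of $\xi_1^2$ over $\varphi$ is $\frac12R(k)^2+O(L^{-1})$.
\end{proof}

\section{The nonlinear background for $0\le t\le L$}\label{S:background}

From now on $0<\kappa\le\frac1{25}$ and
$$\Lambda=L^\kappa,\qquad a=\Lambda/L\le L^{-0.96}.$$
Let $U_*$ be the solution of EM with data $aV(0)$. It is axisymmetric, by
uniqueness. Lemma \ref{L:diff} loses a factor $e^{C\Lambda}$ on $[0,L]$, so we
need an exponentially accurate approximation of $U_*$.

\begin{proposition}\label{P:bg}
For each $m$ and all sufficiently large $L$, the solution $U_*$ exists on
$[0,L]$, and
$$\sup_{0\le t\le L}\|U_*\|_{H^m}\lesssim L^{\kappa-\frac12},\qquad
\int_0^L\|U_*-aV\|_{W^{m,\infty}}\,dt\lesssim L^{-0.53}.$$
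\end{proposition}

\begin{proof}
Put $U_1=aV$. For $j\ge2$ define
$$F_j=\sum_{i+l=j}Q(U_i,U_l),\qquad
U_j(t)=\int_0^te^{(t-t')\mathcal L}F_j(t')\,dt' .$$
These functions are admissible and have Fourier support in $|\xi|\lesssim j$.
Let $\|\cdot\|_X$ be the largest of the norms in $L^\infty_tL^2_x$,
$L^4_tL^4_x$ and $L_t^{100/49}L_x^{100}$ on $[0,L]$. Put $\theta=L^{-0.01}$ and
$J=\lceil L^{0.04}\rceil$.

\textbf{Step 1}. We claim that
\begin{equation}\label{E:iter}
\|U_j\|_X\le L^{-1.02}\theta^j\qquad\text{for }2\le j\le J.
\end{equation}
By \eqref{E:V2}, $V(t)$ and its derivatives are bounded in $L^q_x$ for every
$q>3$. Taking $q=\frac{16}5$ gives
$\|F_2\|_{L_t^{8/7}L_x^{8/5}}\lesssim a^2L^{7/8}\le L^{-1.045}$. Lemma
\ref{L:Str} with $(\tilde p,\tilde q)=(8,\frac83)$ now gives \eqref{E:iter} for
$j=2$.

Suppose that \eqref{E:iter} holds for the indices in $\{i,l\}$ other than $1$,
and that $i+l\ge3$. By \eqref{E:Q} and the Fourier support,
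$\|Q(U_i,U_l)\|_2\lesssim(i+l)\|U_i\|_4\|U_l\|_4$. If $i=1$, then
$$\int_0^L\|U_1\|_4\|U_l\|_4\,dt\lesssim aL^{3/4}\|U_l\|_X
\le L^{-1.22}\theta^{1+l}.$$
If $i,l\ge2$, the corresponding integral is at most
$L^{1/2}\|U_i\|_X\|U_l\|_X\le L^{-1.54}\theta^{i+l}$. In both cases
\begin{equation}\label{E:pair}
\|Q(U_i,U_l)\|_{L^1_tL^2_x}\lesssim(i+l)L^{-1.22}\theta^{i+l}.
\end{equation}
For $3\le j\le J$, Lemma \ref{L:Str} with $\tilde p=\infty$ then gives
$\|U_j\|_X\lesssim j^4L^{-1.22}\theta^j\lesssim L^{-1.06}\theta^j$. This closes
the induction when $L$ is large.

\textbf{Step 2}. Let $Z=\sum_{j\le J}U_j$. By \eqref{E:iter} and Bernstein's
inequality, for every fixed $m'$,
$$\|Z-aV\|_{L^\infty_tH^{m'}}\lesssim L^{-1},\qquad
\|Z-aV\|_{L^1_tW^{m',\infty}}\lesssim L^{0.51}\sum_{j\ge2}j^{m'+1}\|U_j\|_X
\lesssim L^{-0.53}.$$
In particular $\|Z\|_{L^1_tW^{m',\infty}}\lesssim\Lambda\le J$.

The function $Z$ is admissible. Its error $F$ in EM is, up to sign, the sum of
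$Q(U_i,U_l)$ over $i,l\le J$ with $i+l>J$. Take $\sigma=m+3$. By \eqref{E:pair},
$\|F\|_{L^1_tH^\sigma}\lesssim J^{\sigma+3}\theta^J$. Lemma \ref{L:diff} and a
continuity argument show that $U_*$ exists on $[0,L]$ and
$$\|U_*-Z\|_{L^\infty_tH^\sigma}\lesssim e^{CJ}J^{\sigma+3}L^{-J/100}\le L^{-2}.$$
Together with \eqref{E:V1}, this proves the proposition.
\end{proof}

We next follow a ray of electron sound in this background. Put
$$c_*=c\sqrt{1+n_*},\qquad h(t,x,\xi)=v_*\cdot\xi+c_*|\xi|,\qquad
\lambda=v_{*,3}+c_* .$$
On the axis, symmetry forces $v_{*,\perp}=0$ and $\nabla_\perp\lambda=0$. So $h$
has the bicharacteristic $(z(t)e_3,\zeta(t)e_3)$ given by
$$\dot z=\lambda(t,ze_3),\quad z(0)=0,\qquad
\dot\zeta=\gamma\zeta,\quad\zeta(0)=1,\qquad
\gamma(t)=-\partial_3\lambda(t,ze_3).$$
The transverse motion near this ray will be governed by the quadratic
Hamiltonian on $\R^2\times\R^2$
\begin{equation}\label{E:Hperp}
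H_\perp(t,X,\Xi)=\tfrac12c_*|\Xi|^2+\tfrac12(\partial_1^2\lambda)|X|^2
+\Xi\cdot\big(\nabla_\perp v_{*,\perp}+\tfrac\gamma2\big)X .
\end{equation}
Its coefficients are evaluated at $(t,z(t)e_3)$, and
$\nabla_\perp v_{*,\perp}$ is the Jacobian matrix.

\begin{lemma}\label{L:ray}
For large $L$ we have $\frac12\le\zeta\le2e^{2\Lambda}$ on $[0,L]$ and
$\zeta(L)\ge\frac12e^\Lambda$. The linear flow of $H_\perp$ between any two times
in $[0,L]$ has norm $O(L^{1/2})$.
\end{lemma}

\begin{proof}
\text bf{}\textbf{Step 1}. Put $r=\lambda-c-a\ell(V)$. Since
$\lambda=c+\ell(U_*)+O(n_*^2)$ and $a^2L\le L^{-0.92}$, Proposition \ref{P:bg}
gives $\|r\|_{L^1_tW^{2,\infty}}\lesssim L^{-0.53}$. By \eqref{E:V3},
$y=z-ct$ solves
$$\dot y=a\chi(z/cL)g(y)+r,\qquad y(0)=0.$$
For small $y$ we have $yg(y)\le0$. Hence $\frac d{dt}|y|\le|r|$, and
$|y|\lesssim L^{-0.53}$ on $[0,L]$.

Call a function of $t$ \emph{negligible} if its norm in $L^1(0,L)$ is
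$O(\Lambda L^{-0.53})$. Replacing $z(t)$ by $ct$ in a derivative of $aV$ causes a
negligible error. By \eqref{E:V3}, up to negligible terms,
$$\gamma=a\chi(t/L),\qquad \partial_1^2\lambda=a\chi(t/L),\qquad
\nabla_\perp v_{*,\perp}+\tfrac\gamma2=a\Gamma_0(t).$$
Here $|\Gamma_0|\lesssim1$ and $|\dot\Gamma_0|\lesssim L^{-1}$, by \eqref{E:V2}.
Thus $\log\zeta(t)=a\int_0^t\chi(t'/L)\,dt'+o(1)$, which gives the bounds on
$\zeta$.

\textbf{Step 2}. Write $H_\perp=H_0+H_1$, where
\begin{align*}
H_0&=\tfrac c2|\Xi|^2+\tfrac a2\chi(t/L)|X|^2+a\,\Xi\cdot\Gamma_0X,\\
H_1&=\tfrac12\alpha_1|\Xi|^2+\tfrac12\alpha_2|X|^2+\Xi\cdot\Gamma_1X.
\end{align*}
Then $\alpha_2$ and $\Gamma_1$ are negligible, and $\alpha_1=c_*-c$ satisfies
$\|\alpha_1\|_{L^1}\lesssim\Lambda$. Since $a$ is small,
$H_0\sim|\Xi|^2+a|X|^2$. Along the flow of $H_\perp$,
$$\Big|\frac{dH_0}{dt}\Big|\le|\partial_tH_0|+|\{H_0,H_1\}|
\lesssim\big(L^{-1}+a^{1/2}|\alpha_1|+a^{-1/2}|\alpha_2|+|\Gamma_1|\big)H_0 .$$
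The coefficient has integral $O(1)$, because
$a^{-1/2}\Lambda L^{-0.53}=\Lambda^{1/2}L^{-0.03}\le L^{-0.01}$. So $H_0$ changes
by at most a constant factor, and the flow has norm $O(a^{-1/2})$.
\end{proof}

\section{Wave packets at frequency $N\ge e^{\Lambda/M}$}\label{S:packet}

If $U=U_*+W$ solves EM, then
\begin{equation}\label{E:W}
\partial_tW+\sum_jA_j\partial_jW+\mathcal CW=\mathcal Q(W),\qquad
\|\mathcal Q(W)\|_2\lesssim\|W\|_2\|W\|_{W^{1,\infty}} .
\end{equation}
Here and below $A_j=A_j(U_*)$ and $S=S(U_*)$, and the matrix $\mathcal C$ depends
on $U_*$ and $\nabla U_*$. We will test \eqref{E:W} against an approximate null
solution of the adjoint operator
$$\mathcal P\Psi=\partial_t\Psi+\sum_j\partial_j(A_j^T\Psi)-\mathcal C^T\Psi .$$
The test function does not have to be admissible.

At $U_*=0$ the eigenvalues of $\sum_jA_j\xi_j$ are $0$, $\pm k$, $\pm ck$ and
$\pm bk$. Since $1<c<b$ and $U_*$ is small, $h$ is a simple eigenvalue, uniformly
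separated from the others. A corresponding eigenvector is
$$\mathbf r(t,x,\xi)=(c_*/c^2,\ \xi/|\xi|,\ 0,0,0,0),$$
and $S\mathbf r$ is an eigenvector of the transpose. Let
$$\phi_N(x)=(N/\pi)^{3/4}e^{iNx_3-N|x|^2/2}.$$

For Theorem \ref{T:loss}, the initial frequency $N$ must be allowed to be an
arbitrarily small power of $\zeta(L)$. This is beyond the range of the usual
estimates for coherent states. We handle it by rescaling with the compression.

\begin{lemma}\label{L:packet}
Fix $M\ge1$, $j\ge1$ and $s\ge0$. For large $L$ and every $N\ge e^{\Lambda/M}$
there is a smooth function $\Psi$ on $[0,L]\times\R^3$ such that
\begin{gather}
\|\Psi(0)-(S\mathbf r)(0,0,e_3)\phi_N\|_2\lesssim N^{-1/4},\label{E:P1}\\
\|\Psi(t)\|_2\lesssim1,\qquad\|\mathcal P\Psi(t)\|_2\lesssim N^{-j}
\qquad(0\le t\le L),\label{E:P2}\\
\|\Psi(L)\|_{H^{-s}}\lesssim N^{-s}e^{-(s+\frac12)\Lambda}.\label{E:P3}
\end{gather}
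\end{lemma}

\begin{proof}
We use three facts throughout. First, $N$ exceeds any fixed power of $L$.
Second, $\frac12\le\zeta\le2N^{2M}$. Third, any fixed number of space-time
derivatives of $U_*$ are bounded uniformly in $L$, by Proposition \ref{P:bg} and
the equation. Let $l_0$ be a large integer depending on $M$ and $j$, and let
$\Op$ denote the standard quantization.

\textbf{Step 1} (reduction to a scalar equation). There are a vector symbol
$w=w_0+w_{-1}+\cdots$ and a scalar symbol $p=h+p_0+p_{-1}+\cdots$, both finite
sums, with $w_0=S\mathbf r$ and
\begin{equation}\label{E:dec}
\mathcal P\Op(w)=\Op(w)\big(\partial_t+i\Op(p)\big)+\Op(w_{\rm err}).
\end{equation}
Here $w_{\rm err}$ has order $-l_0$. The terms $w_{-l}$ and $p_{-l}$ are
homogeneous of degree $-l$ for $|\xi|\ge1$, and all symbols are cut off near
$\xi=0$.

To construct them, expand both sides by the symbol calculus. The terms of order
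$1$ agree by the choice of $w_0$. The terms of order $-l$, for $l\ge0$, give
$$\Big(\sum_jA_j^T\xi_j-h\Big)w_{-l-1}-p_{-l}w_0=\text{terms already determined}.$$
This can be solved because $h$ is simple. All symbol seminorms that we use are
bounded uniformly in $t$ and $L$.

\textbf{Step 2} (rescaling). Introduce the canonical coordinates $(X,\Xi)$ by
\begin{align*}
x_\perp&=(N\zeta)^{-1/2}X_\perp,& x_3&=z+N^{-1/2}\zeta^{-1}X_3,\\
\xi_\perp&=(N\zeta)^{1/2}\Xi_\perp,& \xi_3&=N\zeta(1+N^{-1/2}\Xi_3).
\end{align*}
The corresponding unitary map is
$T_tf(x)=N^{3/4}\zeta\,e^{i\sqrt NX_3}f(X)$. We have
$\partial_tX_\perp=\frac\gamma2X_\perp$ and
$\partial_tX_3=\gamma X_3-\sqrt N\zeta\dot z$. Therefore
\begin{equation}\label{E:conj}
T_t^{-1}(\partial_t+i\Op(p))T_t
=\partial_t+\gamma+i\Op\big(\tilde h+\tfrac\gamma2X_\perp\cdot\Xi_\perp+p-h\big),
\end{equation}
where the symbol on the right is regarded as a function of $(X,\Xi)$, and
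$$\tilde h=h-\dot z\,\xi_3+\gamma\,(x_3-z)\xi_3 .$$

Expand $\tilde h$ at $X=\Xi=0$. Since $\tilde h$ is homogeneous of degree $1$ in
$\xi$, a monomial of total degree $d$, of degree $d_\perp$ in
$(X_\perp,\Xi_\perp)$ and of degree $d_3$ in $X_3$ has a coefficient of size
$$O\big(N^{1-d/2}\,\zeta^{1-d_3-d_\perp/2}\big).$$
By axisymmetry, only even $d_\perp$ occur. The terms with $d_\perp=0$ come from
$(\lambda(t,x_3e_3)-\dot z+\gamma(x_3-z))\xi_3$, so they have $d_3\ge2$. Hence
\emph{no positive power of $\zeta$ occurs}, and there are no terms of degree
$d\le1$. The quadratic part of
$\tilde h+\frac\gamma2X_\perp\cdot\Xi_\perp$ is
$$H_2=H_\perp(t,X_\perp,\Xi_\perp)+\tfrac12\zeta^{-1}(\partial_3^2\lambda)X_3^2,$$
with $H_\perp$ as in \eqref{E:Hperp}. The coefficients of degree $d$ of $p_{-l}$
are $O(N^{-l-d/2})$. It follows that \eqref{E:conj} equals
\begin{equation}\label{E:exp}
\partial_t+iH_2^{\rm W}+\vartheta(t)+\sum_{l=1}^{l_0}N^{-l/2}P_l(t)+\mathcal R .
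\end{equation}
Here $H_2^{\rm W}$ is the self-adjoint Weyl quantization of $H_2$, and
$\vartheta$ is a bounded scalar. Each $P_l$ is a differential operator with
polynomial coefficients, whose degrees and coefficients are bounded uniformly in
$t,L,N$.

The symbol of $\mathcal R$, and any fixed number of its derivatives, are
$O(\zeta N^{-(l_0+1)/2}\la X,\Xi\ra^{C})$. In the region $|\Xi|\le\sqrt N/4$ we
have $|\xi|\ge N\zeta/2$, and this is Taylor's theorem. Outside that region, all
terms are bounded by fixed powers of $N\zeta\la X,\Xi\ra$. Since
$\zeta\le2N^{2M}$ and $\la\Xi\ra\gtrsim\sqrt N$ there, the bound holds after
increasing $C$.

\textbf{Step 3} (solving to high order). By Lemma \ref{L:ray} and the form of
$H_2$, the flow of $H_2$ between any two times in $[0,L]$ has norm $O(L)$. The
unitary propagator of $\partial_t+iH_2^{\rm W}$ conjugates $X$ and $D_X$ into
their images under this flow. So it increases Schwartz seminorms by at most
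powers of $L$.

Let $f_0$ solve $(\partial_t+iH_2^{\rm W})f_0=0$ with
$f_0(0)=\pi^{-3/4}e^{-|X|^2/2}$. For $1\le l\le l_0$, solve
$$(\partial_t+iH_2^{\rm W})f_l=-\sum_{l'=1}^lP_{l'}f_{l-l'},\qquad f_l(0)=0.$$
Every Schwartz seminorm of $f_l$ is bounded by a power of $L$, and
$\|f_0(t)\|_2=1$. Put
$$\alpha(t)=\exp\Big(-\int_0^t\vartheta\Big),\qquad
f=\alpha\sum_{l=0}^{l_0}N^{-l/2}f_l,\qquad \Psi=\Op(w)T_tf .$$
The part of $\hat f$ in $|\Xi|>\sqrt N/4$ is smaller in $L^2$ than $|\alpha|$
times any fixed power of $N^{-1}$. The rest corresponds to $|\xi|\ge N\zeta/2$.
Hence, for each fixed $s'\ge0$,
\begin{equation}\label{E:neg}
\|\Psi\|_{H^{-s'}}\lesssim\|T_tf\|_{H^{-s'}}\lesssim|\alpha|(N\zeta)^{-s'}.
\end{equation}
By \eqref{E:dec}, \eqref{E:exp} and \eqref{E:neg}, if $l_0\ge2j+4M$ then
\begin{equation}\label{E:res}
\|\mathcal P\Psi\|_2\lesssim|\alpha|L^C\zeta N^{-(l_0+1)/2}\lesssim|\alpha|N^{-j}.
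\end{equation}
Taylor's theorem also gives
\begin{equation}\label{E:lead}
\Psi=\alpha\,(S\mathbf r)(t,ze_3,e_3)\,T_tf_0+O_{L^2}(|\alpha|N^{-1/4}),\qquad
\|(x-ze_3)T_tf_0\|_2\lesssim N^{-1/4}.
\end{equation}
At $t=0$ this is \eqref{E:P1}.

\textbf{Step 4} (the amplitude). It remains to show that
$|\alpha|\sim\zeta^{-1/2}$. Put $\Phi=S^{-1}\Psi$ and
$\mathcal N=\int S\Phi\cdot\bar\Phi$. Integration by parts gives
$$\dot{\mathcal N}=-\int G\Phi\cdot\bar\Phi+2\Re\int\mathcal P\Psi\cdot\bar\Phi,
\qquad G=\partial_tS+\sum_j\partial_j(SA_j)-S\mathcal C-\mathcal C^TS .$$
On a real vector $(\tilde n,\tilde v,0,0,0,0)$, the quadratic form of $G$ is
$$-\eps\big(c^2\tilde n^2\dv v_*
+2(1+n_*)\,\tilde v\cdot(\tilde v\cdot\nabla)v_*\big).$$
To check this, differentiate $\eps\int c^2\tilde n^2+(1+n_*)|\tilde v|^2$ along
the linearized electron equations and use the continuity equation for $n_*$.
On the ray we therefore have
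$$S\mathbf r\cdot\mathbf r=2\eps(1+n_*),\qquad
\frac{G\mathbf r\cdot\mathbf r}{S\mathbf r\cdot\mathbf r}
=-\tfrac12\dv v_*-\partial_3v_{*,3}.$$
Along the ray, the continuity equation also gives
$\frac d{dt}\log c_*=-\frac12\dv v_*+\partial_3c_*$, while
$\frac d{dt}\log\zeta=-\partial_3v_{*,3}-\partial_3c_*$. So the quotient above
equals $\frac d{dt}\log(c_*\zeta)$. By \eqref{E:res} and \eqref{E:lead},
$$\mathcal N\sim|\alpha|^2,\qquad
\frac d{dt}\log(c_*\zeta\mathcal N)=O(N^{-1/4}).$$
Since $LN^{-1/4}\le1$, we conclude that $|\alpha|\sim\zeta^{-1/2}$. Now
\eqref{E:P2} and \eqref{E:P3} follow from \eqref{E:neg}, \eqref{E:res} and Lemma
\ref{L:ray}.
\end{proof}

\section{Norm inflation for $s\ge s_0$ and for $s>\frac52$}\label{S:inflation}

For $\delta>0$ we perturb the electron velocity by a gradient:
$$W_0=\big(0,\ \delta N^{-1}\nabla\Re\phi_N,\ 0,0,0,0\big).$$
This is admissible. For each fixed $s'\ge0$ and $0\le\mu\le1$,
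\begin{equation}\label{E:W0}
\|\la x\ra^\mu W_0\|_{H^{s'}}\lesssim\delta N^{s'} .
\end{equation}

\begin{proposition}\label{P:main}
Let $\sigma>\frac52$. There is $C_0=C_0(\sigma,\eps,c,b)\ge1$ with the following
property. Fix $M\ge1$ and $s\ge0$, let $L$ be large, and suppose
$$N\ge e^{\Lambda/M},\qquad \delta N^\sigma\le e^{-C_0\Lambda}.$$
Then the solution $U=U_*+W$ with data $aV(0)+W_0$ exists on $[0,L]$, and
$$\sup_{0\le t\le L}\|W\|_{H^\sigma}\le L^{-1},\qquad
\|W(L)\|_{H^s}\gtrsim\delta N^se^{(s+\frac12)\Lambda}.$$
\end{proposition}

\begin{proof}
Apply Lemma \ref{L:diff} with $Z=U_*$. By \eqref{E:V2} and Proposition
\ref{P:bg}, $\|U_*\|_{L^1_tW^{m,\infty}}\lesssim\Lambda$. So there is
$C_1=C_1(\sigma,\eps,c,b)$ such that
$$\|W(t)\|_2\le\delta e^{C_1\Lambda},\qquad
\|W(t)\|_{H^\sigma}\le\delta N^\sigma e^{C_1\Lambda}$$
as long as $\|W\|_{H^\sigma}\le L^{-1}$. Note that $C_1$ does not depend on $M$
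or $s$. Take $C_0=2C_1+1$. Then $\|W\|_{H^\sigma}\le e^{-(C_1+1)\Lambda}$, which
is much smaller than $L^{-1}$. By continuity, the solution exists and these
bounds hold on all of $[0,L]$.

Let $\Psi$ be given by Lemma \ref{L:packet} with $j\ge M(C_1+1)$, and put
$I(t)=\int W\cdot\bar\Psi\,dx$. By \eqref{E:W} and \eqref{E:P2},
$$|\dot I|\le\|\mathcal Q(W)\|_2\|\Psi\|_2+\|W\|_2\|\mathcal P\Psi\|_2
\lesssim\|W\|_2\big(\|W\|_{H^\sigma}+N^{-j}\big)\lesssim\delta e^{-\Lambda}.$$
Hence $I(L)=I(0)+o(\delta)$ as $L\to\infty$.

We have $N^{-1}\nabla\phi_N=ie_3\phi_N+O_{L^2}(N^{-1/2})$ and
$\int\phi_N^2\to0$. So \eqref{E:P1} gives
$$I(0)=\delta\eps\int\Re(i\phi_N)\,\overline{\phi_N}\,dx+o(\delta)
=\tfrac i2\delta\eps+o(\delta).$$
Therefore $\delta\lesssim|I(L)|\le\|W(L)\|_{H^s}\|\Psi(L)\|_{H^{-s}}$, and
\eqref{E:P3} finishes the proof.
\end{proof}

In the next two proofs, $U_*$ is harmless. Indeed, \eqref{E:V1} gives
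$\|\la x\ra^\mu aV(0)\|_{H^m}\lesssim L^{\kappa+\mu-1/2}$, and Proposition
\ref{P:bg} gives $\|U_*(t)\|_{H^m}\lesssim L^{\kappa-1/2}$, for each fixed $m$.

\begin{proof}[Proof of Theorem \ref{T:loss}]
Let $C_0$ be the constant for $\sigma=3$, and set
$$s_0=C_0+2,\qquad N=e^{\Lambda/M},\qquad\delta=e^{-(C_0+1)\Lambda}.$$
Since $M\ge3$, we have $\delta N^3\le\delta N^M=e^{-C_0\Lambda}$. So Proposition
\ref{P:main} applies, and \eqref{E:W0} gives
$\|\la x\ra^\mu W_0\|_{H^M}\lesssim e^{-\Lambda}$. Finally,
$$\|W(L)\|_{H^{s_0}}\gtrsim e^{(s_0+\frac12-C_0-1)\Lambda}=e^{3\Lambda/2}.$$
Hence $\|U(L)\|_{H^{s_0}}\ge e^\Lambda$ for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:same}]
Take $M=1$ and $\delta=L^{-1}N^{-s}$ in Proposition \ref{P:main}. Since
$\sigma<s$, its hypotheses hold when $N$ is large enough in terms of $L$. Then
$\|\la x\ra^\mu W_0\|_{H^s}\lesssim L^{-1}$ and
$\|W(L)\|_{H^s}\gtrsim L^{-1}e^{3\Lambda}$.
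\end{proof}

\section{Generic solutions are unbounded}\label{S:generic}

\begin{proof}[Proof of Theorem \ref{T:generic}]
For $j\ge1$, let $\mathcal G_j$ be the set of $U_0\in\mathcal O$ such that
$\|U(t)\|_{H^s}>je^{t^\kappa}$ for some $t<T^*$. It is open, by continuous
dependence. The space $\mathcal X$ is a Banach or Fr\'echet space, and the set in
the theorem is $\bigcap_j\mathcal G_j$. By Baire's theorem, it suffices to show
that each $\mathcal G_j$ is dense.

\textbf{Step 1}. Admissible data in $C_c^\infty$ are dense in $\mathcal X$. To
see this, first cut off to a compact frequency annulus, which preserves
\eqref{E:adm}. Then $\eps v+u=\nabla\psi$ with $\psi\in H^\infty$. Multiply $n$,
$v$, $E$ and $\psi$ by a wide spatial cutoff, and redefine
$$\rho=n+\dv E,\qquad u=\nabla\psi-\eps v,\qquad B=\eps\curl v.$$

\textbf{Step 2}. Let $U_0^{(1)}\in\mathcal O\cap C_c^\infty$. If its lifespan is
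finite, then its $H^s$ norm is unbounded, so $U_0^{(1)}\in\mathcal G_j$. We may
therefore assume that its solution $U^{(1)}$ is global.

Apply Theorem \ref{T:loss} or Theorem \ref{T:same} with exponent $\frac1{25}$,
$\mu=0$ and $L$ large. We obtain data $U_0^{(2)}$, in any prescribed neighborhood
of $0$ in $\mathcal X$, whose solution satisfies
$$\|U^{(2)}(L)\|_{H^s}>2je^{L^\kappa}.$$
By Step 1 and continuous dependence, we may take $U_0^{(2)}\in C_c^\infty$.

For $|x_0|$ large, $U^{(1)}$ and $U^{(2)}(\cdot-x_0)$ have disjoint supports on
$[0,L]$, by finite speed of propagation. Their sum is then the solution with data
$U_0^{(1)}+U_0^{(2)}(\cdot-x_0)$. As $|x_0|\to\infty$, the two summands become
orthogonal in $H^s$ at time $L$. So these data belong to $\mathcal G_j$ for large
$|x_0|$. The norms of $\mathcal X$ are translation invariant, so these data are
as close to $U_0^{(1)}$ as we wish.
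\end{proof}

\end{document}
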